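\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{const}[theorem]{Construction}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{result}[theorem]{Result}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title{The high-dimensional No-Three-In-Line problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At most $dn$ points of the grid $[1,n]^d$ can be in general position, because $n$ hyperplanes cover the grid. For $d=2$, deciding whether this bound is attained is the classical No-Three-In-Line problem, and the conjectured answer for large $n$ is negative. We prove that for every $d\ge330$ and all sufficiently large $n$ the maximum is exactly $dn$. We also improve on the modular moment curve, which has $n-o(n)$ points, by a constant factor in every dimension $d\ge17$.
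\end{abstract}

\section{Introduction}

A subset of $\rr^d$ is in \emph{general position} if no hyperplane contains $d+1$ of its points. Let $f_d(n)$ be the largest size of such a subset of $[n]^d$, where $[n]=\{1,\dots,n\}$. Each hyperplane $x_1=t$ holds at most $d$ points, so
\[
f_d(n)\le dn.
\]
Determining $f_2(n)$ is the No-Three-In-Line problem of Dudeney \cite{Dud}. For its history and its versions in higher dimensions, see \cite{BK,BMP,PW}. The basic question is whether the pigeonhole bound is ever the truth.

\begin{question}\label{que}
Is there a dimension $d\ge2$ such that $f_d(n)=dn$ for all large $n$?
\end{question}

We show that the answer is yes, and that all large dimensions have this property.

In the plane, the modular parabola of Erd\H{o}s \cite{Roth} gives $n-o(n)$ points, and the hyperbola of Hall, Jackson, Sudbery and Wild \cite{HJSW} gives $\frac32n-o(n)$. The constant $\frac32$ was passed only recently, by random greedy methods. Prellberg \cite{Pre} proves the constant $1.505$ and reports claims by others of up to $1.545$. Guy and Kelly \cite{GK} conjectured that $f_2(n)/n$ tends to a constant smaller than $2$. Nagy, Nagy and Woodroofe \cite{NNW} studied the problem in the infinite grid (see also \cite{Gho}). Their experiments suggested that greedy procedures reach linear size with no algebraic input.

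In higher dimensions the parabola is replaced by the moment curve $(t,t^2,\dots,t^d)\bmod p$, which gives $f_d(n)\ge n-o(n)$. We know of no earlier construction with a better leading constant in large dimensions, so the gap has been a factor of $d$.

Much more is known when extra points are allowed on each line or hyperplane. Following \cite{KNS,GrK}, Ghosal, Goenka, Grebennikov, Keevash, Kwan and Pham \cite{six} proved that for $k\ge3$ and large $n$ the planar grid contains $kn$ points with at most $k$ on a line. They also obtained asymptotic results in higher dimensions. Their method relies on a few heavy directions accounting for almost all forbidden configurations. For hyperplanes, this is so when at least $d+1$ points are allowed, but it fails for general position. In a random set of linear size, a typical point lies in order $\log n$ forbidden $(d+1)$-tuples, and all scales contribute equally. This logarithm is the obstacle in the plane as well.

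\begin{theorem}\label{thm:main}
For every $d\ge330$ there is an $n_0$ such that $f_d(n)=dn$ for all $n\ge n_0$.
\end{theorem}

The same proof gives a lower bound in smaller dimensions.

\begin{theorem}\label{thm:second}
For every $d\ge17$ we have $f_d(n)\ge c_dn-o(n)$, where
\[
c_d=\min\Big\{d,\ \big(d^3/253\big)^{1/2}\big(2500\,d^6\big)^{-1/d}\Big\}>1.
\]
\end{theorem}

The method gives nothing new for $d=2$, where the problem stays open.

The proof has three ingredients. First, we estimate the coefficient of the logarithm above. For $dn$ points it is at most $d^{O(1)}(253/d)^{d/2}$. A greedy procedure is therefore left with a fraction $n^{-\varepsilon}$ of the grid to choose from, where $\varepsilon$ is tiny when $d$ is large.

Second, we cut the problem into small pieces. In each coordinate we take $d$ copies of every value, and distribute them at random among small groups. Each group determines a small subgrid, in which we select a perfect matching. This puts exactly $d$ points on every axis-parallel hyperplane. The local lemma lets us arrange that the groups and the other relevant hyperplanes form no short cycles.

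Third, we visit the groups one at a time. Every candidate point carries a weight, which becomes zero when the point is blocked and otherwise grows to compensate for the risk it has survived. We choose the matching of each group with marginals close to these weights.

The update rule for the weights, and the use of a supermartingale to bound their mixed moments, are adapted from Prellberg's planar sweep \cite{Pre}, which credits these ideas in part to an earlier online manuscript. Passing to a random subsystem without short cycles goes back to Koml\'os, Pintz and Szemer\'edi \cite{KPS}. Within each group we use the absorbing method \cite{RRS}. The order of magnitude in Claim~\ref{cl:hyp}(2) corresponds to Katznelson's count of singular matrices \cite{Kat}, but we need an explicit and uniform constant.

Section 2 collects notation and background results. Section 3 proves both theorems. In Section 4 we discuss the remaining dimensions and state some open problems.

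\section{Preliminaries}

\begin{nota}
The dimension $d\ge17$ is fixed, $n$ is large, and implied constants depend only on $d$. An event is \emph{negligible} if its probability is $n^{-\omega(1)}$. We write $e_k$ for the $k$th elementary symmetric polynomial and $\kappa_d$ for the volume of the unit ball in $\rr^d$.

Every hyperplane $L$ below has an equation $a\cdot x=b$, with $a\in\zz^d$ primitive and $b\in\zz$. Its \emph{height} is the Euclidean norm $|a|$. The \emph{axis hyperplanes} are those of height $1$. We call $L$ \emph{spanned} if it is the affine hull of $L\cap[n]^d$, and we put
\[
\rho(L)=|L\cap[n]^d|/n^{d-1}.
\]
All sums over hyperplanes run over the spanned ones.
\end{nota}

There are at most $n^{d^2}$ spanned hyperplanes, and every set of grid points that does not span $\rr^d$ affinely lies on one of them. A uniformly random grid point lies on $L$ with probability $\rho(L)/n$.

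\begin{result}[see \cite{Cas}]\label{res:lattice}
Let $\Lambda\subset\rr^d$ be a lattice of rank $r$ with successive minima $\lambda_1\le\dots\le\lambda_r$. Then $\prod\lambda_i=\Theta(\det\Lambda)$. A ball of radius $t$ contains $O(\prod(1+t/\lambda_i))$ points of $\Lambda$. The dual lattice has a nonzero vector of length $O(1/\lambda_r)$.

For primitive $a$, the lattice $\Lambda_a=\zz^d\cap a^\perp$ has determinant $|a|$, and its dual is the orthogonal projection of $\zz^d$ onto $a^\perp$.
\end{result}

\begin{result}[Schmidt \cite{Sch}]\label{res:schmidt}
There are $O(t^d)$ lattices of rank $2$ and determinant at most $t$ that are intersections of $\zz^d$ with a plane through the origin.
\end{result}

\begin{result}[Ball \cite{Ball}]\label{res:ball}
Every hyperplane section of the unit cube has $(d-1)$-dimensional volume at most $\sqrt2$.
\end{result}

\begin{result}[Molloy, Reed \cite{MR}]\label{res:MR}
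Suppose that a $d$-uniform hypergraph has degrees at most $\Delta$ and codegrees at most $C$, where $\Delta/C$ is large. Then its edges can be partitioned into at most
\[
\Delta\big(1+O((\Delta/C)^{-1/d}\log^4\Delta)\big)
\]
matchings.
\end{result}

We also use the local lemma for random bijections. Let $\zeta_1,\dots,\zeta_d$ be independent uniformly random bijections between finite sets, whose $2d$ domains and ranges are pairwise disjoint. An \emph{atom of size $k$} is an event that consistently prescribes the images of $k$ elements. It \emph{involves} these elements and their images.

\begin{result}[see \cite{ES,LS,HSS}]\label{res:LLL}
Let $\mathcal A$ be a family of atoms of size at most $K$. Suppose that, for each element of a domain or range, the atoms of $\mathcal A$ involving it have total probability at most $\nu\le1/(8K)$. Then with positive probability no atom of $\mathcal A$ occurs. Conditioned on this, any atom $E$ of size $k$ has probability at most $(1-2\nu)^{-2k}\PP(E)$.
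\end{result}

This is the lopsided local lemma with weights $2\PP(A)$, where two atoms are adjacent if they involve a common element. The usual proof of negative dependence, by exchanging images, applies to several bijections at once.

We record two tail bounds that do not require independence.

\begin{claim}\label{cl:tail}
\begin{enumerate}
\item[]
\item If $0\le\xi_i\le\iota$ and $\EE e_k(\xi)\le2\mu^k/k!$, then for $t>k\iota$ we have
\[
\PP\Big(\sum\xi_i\ge t\Big)\le2\Big(\frac{\mu}{t-k\iota}\Big)^k.
\]
\item Suppose that $|\xi_1|,\dots,|\xi_k|\le M$, and that every nonempty product of distinct $\xi_i$ has mean zero. Then their average $\bar\xi$ satisfies $\PP(|\bar\xi|\ge t)\le2e^{-kt^2/(2M^2)}$. The same holds for a convex combination of such averages.
\end{enumerate}
\end{claim}

\begin{proof}
If $\sum\xi_i\ge t$, then $k!\,e_k(\xi)\ge(t-k\iota)^k$, so (1) follows from Markov's inequality. For (2), the bound $e^{s\xi}\le\cosh(sM)+(\xi/M)\sinh(sM)$ gives $\EE e^{sk\bar\xi}\le e^{ks^2M^2/2}$. This passes to convex combinations by Jensen's inequality, and we take $s=\pm t/M^2$.
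\end{proof}

The next claim contains the estimates on lattice hyperplanes that we need. Put $\gamma=2^{d/2-1}d(d-1)\kappa_d$.

\begin{claim}\label{cl:hyp}
\begin{enumerate}
\item[]
\item A spanned hyperplane $L$ of height $h$ has $h=O(n^{d-1})$ and $\rho(L)=O(1/h)$. If $h$ is bounded, then $\rho(L)\le1.42/h$.
\item Every $x\in[n]^d$ satisfies $\sum_{L\ni x}\rho(L)^d\le1.1\gamma\log n$.
\item Let $Y\subset[n]^d$ be affinely independent with $1\le|Y|\le d$, and put $r=d+1-|Y|$. Then $\sum_{L\supset Y}\rho(L)^r=O(\log n)$. If $Y$ lies on at most one hyperplane of height at most $H$, where $H\ge1$, then the terms of height greater than $H$ contribute $O(H^{-1}\log n)$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $a$ be the normal of a spanned hyperplane $L$. All minima of $\Lambda_a$ are at most $\sqrt d\,n$, so Result~\ref{res:lattice} gives the first sentence of (1).

Call $a$ \emph{skew} if $\lambda_{d-1}(\Lambda_a)>n/(100d^3)$. Suppose that $a$ is not skew, and consider the Voronoi cells of $L\cap\zz^d$ within $L$. They have volume $|a|$, and those of the grid points lie in a cube of side $n(1+1/(100d^2))$. By Result~\ref{res:ball},
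\begin{equation}\label{eq:ball}
\rho(L)\le\sqrt2\,e^{1/(100d)}/|a|.
\end{equation}
This completes (1), since normals of bounded length are not skew.

Each pair $\pm a$ gives one hyperplane through $x$. Also
\[
\sum_{0<|a|\le O(n^{d-1})}|a|^{-d}=d(d-1)\kappa_d\log n+O(1).
\]
By \eqref{eq:ball}, the normals that are not skew contribute at most $e^{0.01}\gamma\log n+O(1)$ to the sum in (2).

Now let $a$ be skew, with $h\le|a|<2h$. By Result~\ref{res:lattice}, there is a $b\in\zz^d$, not parallel to $a$, at distance $O(1/n)$ from $\rr a$. Subtracting a multiple of $a$, we may assume that $|b|\le2h$. The integer points in the span of $a$ and $b$ form a lattice $\Gamma$ with determinant $O(h/n)$ and with both minima at most $2h$. It has $O(h^2/\det\Gamma)$ points of length less than $2h$. Summing over $\Gamma$ by Result~\ref{res:schmidt}, we find that there are $O(h^2(h/n)^{d-1})$ such vectors $a$. They contribute $O(h/n^{d-1})$ to the sum in (2). Over dyadic $h=O(n^{d-1})$ this adds up to $O(1)$, which proves (2).

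In (3), the normals lie in a sublattice of $\zz^d$ of rank $r$. It has $O(t^r)$ points of length at most $t$, for $t\ge1$, and the first bound follows from (1) by dyadic summation. The second bound is immediate if $r=1$. If $r\ge2$, its hypothesis gives $\lambda_2>H$. The number of points of length at most $t$ is then $O(t^r/H)$ for $t\ge H$, and we sum as before.
\end{proof}

\section{Proof of the main result}

\subsection{Construction}

We use the parameters
\[
\beta=10^{-4}d^{-5},\quad \theta=\beta/100,\quad g=\big\lceil n^{1/(50d^3)}\big\rceil,\quad H=n^{1/(5d)},\quad T=n^{10\beta}.
\]
Note that $T\le g^{1/(20d^2)}$. Stirling's bounds $d!\ge\sqrt{2\pi d}\,(d/e)^d$ and $\kappa_d\le(2\pi e/d)^{d/2}/\sqrt{\pi d}$, together with $4\pi e^3<253$, give
\begin{equation}\label{eq:const}
\frac{2c^d\gamma}{d!}\le\frac d4\Big(\frac{253c^2}{d^3}\Big)^{d/2}\le\beta\qquad\text{for }0<c\le c_d.
\end{equation}
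We have $c_d=d$ exactly when $2500d^6\le(d/253)^{d/2}$. At $d=330$ the logarithms of the two sides are $42.6\ldots$ and $43.8\ldots$, and their difference increases from there on. Hence $c_d=d$ for $d\ge330$. Until the proof of Theorem~\ref{thm:second} we assume that $d\ge330$. This assumption is used only to apply \eqref{eq:const} with $c=d$.

\begin{const}[Main construction]\label{con:main}
Partition $[dn]$ into \emph{groups} of sizes between $g$ and $2g$. A \emph{cell} is a pair $(j,i)\in[d]\times[dn]$, and $j$ is its \emph{coordinate}.
\begin{enumerate}
\item Choose a \emph{labeling}: for each $j$, a bijection from the cells of coordinate $j$ to a copy of $[n]\times[d]$. The first entry of the label of a cell is its \emph{value}.
\item A \emph{site} of a group $G$ is a tuple $v=(i_1,\dots,i_d)\in G^d$. It \emph{uses} the cells $(1,i_1),\dots,(d,i_d)$, whose values form a point $x(v)\in[n]^d$. Sites are \emph{disjoint} if they use no common cell.
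\item In each group $G$, choose a \emph{perfect matching}, that is, $|G|$ pairwise disjoint sites. Our set consists of the points of the $dn$ chosen sites.
\end{enumerate}
\end{const}

We apply geometric terms to a site $v$ by way of its point $x(v)$. A group \emph{meets} a hyperplane if it has a site there. Our goal is that no hyperplane contains $d+1$ chosen sites. This also forces the chosen points to be distinct.

Each axis hyperplane automatically contains exactly $d$ chosen sites. Under a uniform choice, the diagonal $x_1=x_2$ would also receive $d$ on average, which leaves no room for error. We therefore tilt the distribution slightly. Put $\sigma=d^{-3}$ and $\psi(t)=\cos(2\pi(t-\frac12)/n)$, and define
\[
\phi(x)=1-\sigma\sum_{i<j}\psi(x_i)\psi(x_j),\qquad \rho_\phi(L)=n^{1-d}\sum_{x\in L\cap[n]^d}\phi(x).
\]
Then $|\phi-1|\le1/(2d)$. The \emph{mass} of a site $v$ of $G$ is $m_v=|G|^{1-d}\phi(x(v))$.

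\begin{claim}\label{cl:slack}
If $L$ is spanned, has bounded height and is not an axis hyperplane, then $\rho_\phi(L)\le1-\sigma/8$.
\end{claim}

\begin{proof}
For height at least $\sqrt3$ this follows from Claim~\ref{cl:hyp}(1). Otherwise $L$ has an equation $x_i\pm x_j=b$. As $\psi(n+1-t)=\psi(t)$, we may assume that it is $x_j=x_i+b$ with $b\ge0$. Since $\sum_t\psi(t)=0$,
\[
\rho_\phi(L)=\frac1n\sum_{t=1}^{n-b}\big(1-\sigma\psi(t)\psi(t+b)\big).
\]
If $b\ge n/20$, this is at most $0.95(1+\sigma)$. If $b<n/20$, then
\[
\frac1n\sum_{t=1}^{n-b}\psi(t)\psi(t+b)\ge\frac12-\frac1{20}-\frac{2\pi}{20}>\frac18.\qedhere
\]
\end{proof}

\subsection{Bounding lemmas}

Call a hyperplane \emph{rich} if at least $d+1$ groups meet it. Axis hyperplanes are never rich, since each value occurs only $d$ times in each coordinate.

\begin{lemma}\label{lem:label}
There is a random labeling under which any $k\le2g$ cells take any prescribed values with probability at most $2n^{-k}$, and which always has the following properties.
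\begin{enumerate}
\item Every hyperplane containing $d+1$ disjoint sites is rich, and every rich hyperplane is spanned.
\item Two sites of the same group on a rich hyperplane use the same cell in each coordinate in which the normal is nonzero. In particular, they share at least two cells.
\item The incidence graph of groups and rich hyperplanes has no cycle of length at most $8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a hyperplane \emph{low} if its height is at most $H$. A \emph{coplanar set} consists of $d+1$ sites from distinct groups that lie on a hyperplane, any $d$ of them being affinely independent. The following configurations are \emph{bad}. Throughout, $2\le\ell\le4$.
\begin{itemize}
\item[(B1)] Either $d$ disjoint sites that are affinely dependent, or $d+1$ disjoint sites on a hyperplane, two of them from the same group.
\item[(B2)] Coplanar sets $C,C'$ from the same $d+1$ groups, together with a cell used by $C'$ but not by $C$, in whose coordinate the normal of the hyperplane of $C'$ is nonzero.
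\item[(B3)] Distinct groups $G_1,\dots,G_\ell$, sites $v_i,v_i'$ of $G_i$, and distinct low hyperplanes $L_1,\dots,L_\ell$, such that $v_i'$ and $v_{i+1}$ lie on $L_i$ for all $i$ modulo $\ell$.
\item[(B4)] Coplanar sets $C_1,\dots,C_\ell$, each after the first sharing a group with an earlier one, with the following properties. The hyperplane of $C_\ell$ is not low. The set $Y$ of sites of $C_\ell$ in groups that occur earlier satisfies $2\le|Y|\le d$, and lies on at most one low hyperplane.
\end{itemize}

We first count these in an auxiliary model. It has $n$ groups of size $2g$, and its values are independent and uniform in $[2n]$. Each group has $D=(2g)^d$ sites, and disjoint sites give independent uniform points. We apply Claim~\ref{cl:hyp} with $2n$ in place of $n$.

By Claim~\ref{cl:hyp}(2), $d+1$ independent points lie on a hyperplane with probability $O(n^{-d}\log n)$. This also bounds the probability that $d$ points are affinely dependent. The expected number of configurations (B1) is thus $O(D^{d+1}\log n)$.

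For (B2), there are $O(n^{d+1}D^{2d+2})$ choices of the sites and the cell. Reveal all values except that of this cell. The set $C$ is coplanar with probability $O(n^{-d}\log n)$. The $d$ sites of $C'$ that do not use the cell determine the hyperplane of $C'$, so at most one value of the cell will do. The expected number is $O(D^{2d+2}\log n)$.

For (B3), there are $O(n^\ell D^{2\ell}H^{d\ell})$ choices of the sites and the normals $a_i$. Consider the $\ell$ linear forms $a_i\cdot(x(v_i')-x(v_{i+1}))$ in the values. A nontrivial dependence among them, restricted to the cells of a suitable $G_i$, would make the forms $a_i\cdot x(v_i')$ and $a_{i-1}\cdot x(v_i)$ proportional. This would force $L_i=L_{i-1}$. So the forms are independent, and they all vanish with probability at most $n^{-\ell}$. The expected number is $O(D^8H^{4d})$.

For (B4), choose one site of $C_1$, in $nD$ ways. Then choose $C_1,\dots,C_\ell$ in turn, revealing all values in a group when it first occurs. Suppose that $C_i$ has $r$ sites in new groups. Its other sites can be chosen in $O(D^{d+1-r})$ ways. If $r\ge1$, they must be affinely independent, and by Claim~\ref{cl:hyp}(3) the expected number of completions is $O(D^r\log n)$. For $C_\ell$, the second part of that claim saves a factor $H$. The expected number is $O(nD^{4d+4}H^{-1}\log^4n)$.

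Since $D^{4d+4}\log^4n=O(g^{5d^2})=O(n^{1/(10d)})$, the expected number of bad configurations in the auxiliary model is $O(n^{1-1/(10d)})$.

Now take a uniformly random labeling. Let $\mathcal A$ consist of the atoms that label the cells of a configuration so as to make it bad. They have size at most $K=4d(d+1)$. The actual groups embed in the auxiliary ones. Prescribed values on at most $K$ cells are at most $O(1)$ times as likely in the labeling as in the auxiliary model.

By the symmetry between auxiliary groups, the configurations using a given cell make up an $O(1/n)$ fraction of the total above. The same bound holds for the configurations with values in $[n]$ in which some cell of coordinate $j$ has a given value. Indeed, adding any of $0,\dots,n-1$ to all values in coordinate $j$ keeps a configuration bad, and the amount added can be read off from that cell.

Result~\ref{res:LLL} therefore applies with $\nu=O(n^{-1/(10d)})$. We condition on there being no bad configuration. Then $k\le2g$ cells take prescribed values with probability at most
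\[
d^k(dn-k)^{-k}(1-2\nu)^{-2k}=(1+o(1))n^{-k}.
\]

The absence of (B1) gives (1). It also shows that any $d+1$ sites from distinct groups on a hyperplane form a coplanar set. For (2), complete each of the two sites to a coplanar set, using the same $d$ sites from other groups, and use the absence of (B2).

For (3), suppose that $G_1,L_1,\dots,G_\ell,L_\ell$ is a shortest cycle and that $\ell\le4$. By (B3), we may assume that $L_\ell$ is not low. Choose a coplanar set $C_i$ on $L_i$ that has sites in $G_i$ and $G_{i+1}$, and define $Y$ as in (B4). It has sites in both $G_1$ and $G_\ell$, so by (B3) it lies on at most one low hyperplane.

If $\ell\ge3$, then two rich hyperplanes meet at most one common group, and so $|Y|\le3$. If $\ell=2$ and $|Y|=d+1$, then the absence of (B2) shows that $C_1$ lies on $L_2$. This gives $L_1=L_2$, which is false. Thus $2\le|Y|\le d$ in all cases, and we have found a configuration (B4), a contradiction.
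\end{proof}

Let $m(G,L)$ be the total mass of the sites of $G$ on $L$. If $L$ is rich, then by Lemma~\ref{lem:label}(2) there are at most $|G|^{d-2}$ such sites, and so $m(G,L)\le2/g$.

\begin{lemma}\label{lem:load}
Apart from a negligible event, the labeling of Lemma~\ref{lem:label} has the following properties.
\begin{enumerate}
\item Every rich hyperplane $L$ has $\sum_Gm(G,L)\le d\rho_\phi(L)+2\theta$.
\item For every cell, the average of $\phi$ over the sites using it is within $g^{-1/3}$ of $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a spanned hyperplane $L$, and put $\xi_G=\min\{m(G,L),2/g\}$ and $k=\lceil\log^2n\rceil$. For independent uniform values in $[n]$, the expected total mass on $L$ is $d\rho_\phi(L)$. Expanding $e_k$ over sites from distinct groups involves only $kd\le2g$ cells at a time. Hence $\EE e_k(\xi)\le2(d\rho_\phi(L))^k/k!$, and (1) follows from Claim~\ref{cl:tail}(1) and a union bound.

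For a fixed group and coordinate, the values have at most twice the probability that they have under the uniform distribution. By Hoeffding's inequality, the average of $\psi$ over these values is at most $g^{-1/3}$ in absolute value, apart from a negligible event. This implies (2).
\end{proof}

\subsection{Matchings with prescribed weights}

This subsection concerns a single group, which we identify with $[q]$. A \emph{pack} is a sequence $y=(y^1,\dots,y^{d-1})$ of sites. It \emph{fits} a site $z$ if $z,y^1,\dots,y^{d-1}$ are pairwise disjoint. In that case we put $y^0=z$ and define the \emph{switched sites}
\[
u^k=(y_1^{k+1},y_2^{k+2},\dots,y_d^{k+d}),\qquad k\in\zz/d\zz,
\]
with upper indices taken modulo $d$. Each $u^k$ takes one cell from each $y^i$. The switched sites are disjoint, and together they use the same cells as $z$ and the pack. For a function $w$ on the sites we write
\[
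w(z,y)=\prod_{i=1}^{d-1}w(y^i)\prod_kw(u^k).
\]

\begin{lemma}\label{lem:match}
Let $\eta=q^{-1/(2d)}$ and $1\le T\le q^{1/(20d^2)}$. Suppose that $w\colon[q]^d\to\{0\}\cup[\frac12,T]$ satisfies the following conditions.
\begin{itemize}
\item[(a)] For every cell, the average of $w$ over the sites using it is within $\eta$ of $1$.
\item[(b)] For every site $z$, the average of $w(z,y)$ over the packs $y$ that fit $z$ is at least $1/6$.
\end{itemize}
Then, as $q\to\infty$, there is a random perfect matching that contains each site $v$ with probability at most $(1+o(1))q^{1-d}w(v)$, uniformly in $v$ and $w$.
\end{lemma}

\begin{proof}
Put $\mu(v)=q^{1-d}w(v)$. For distinct cells $c,c'$, let $\mu(c,c')$ be the total of $\mu$ over the sites using both. Then $\mu(c,c')\le T/q$, and the corresponding total for three cells is at most $T/q^2$. A pack \emph{absorbs} $z$ if it fits $z$ and $w(z,y)>0$. Note that $T^d\le\eta^{-1/10}$.

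\smallskip\noindent\emph{Reserving packs.}
Draw $r=\lceil\eta^{1/2}q\rceil$ packs, choosing all their sites independently with probability proportional to $w$. Put $\alpha=(d-1)r/q$. By (a), each draw uses a given cell with probability $(1+O(\eta))/q$. Discard every pack containing a site that shares a cell with another drawn site. With probability at least $1/2$, all of the following hold.
\begin{itemize}
\item Only $O(\eta q)$ packs are discarded. This follows from Markov's inequality.
\item Each site $z$ is absorbed by at least $rT^{-d}/10$ drawn packs. Indeed, by (b) each pack absorbs $z$ with probability at least $(1-o(1))T^{-d}/6$, and we apply Chernoff's bound.
\item For each cell $c$, the sum of $\mu(c,c')$ over the cells $c'\ne c$ of the drawn sites, with multiplicity, is $(d-1)\alpha+O(\eta)$. This follows from Hoeffding's inequality, since each draw contributes at most $dT/q$.
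\end{itemize}
We condition on this event. The surviving packs form a matching $A$, and every $z$ is absorbed by at least $2\eta^{3/4}q$ of them.

\smallskip\noindent\emph{Covering most cells.}
Delete all sites that share a cell with $A$. By the Bonferroni inequalities, at every cell not used by $A$ the remaining total of $\mu$ is $\lambda+O(T\eta)$, where $\lambda=1-(d-1)\alpha=1-o(1)$.

Keep each remaining site $v$ independently with probability $w(v)/T$. With probability $1-o(1)$, every cell not used by $A$ lies in $(\lambda+O(T\eta))q^{d-1}/T$ kept sites. We condition on this. The codegrees are at most $q^{d-2}$, so Result~\ref{res:MR} partitions the kept sites into $(\lambda+O(T\eta))q^{d-1}/T$ matchings. Let $M$ be one of them, chosen uniformly.

Given $A$, a site $v$ lies in $M$ with probability at most $(1+o(1))\mu(v)$, and a cell is missed by $A\cup M$ with probability $O(T\eta)$. By Markov's inequality, with probability $1-o(1)$ at most $\eta^{3/4}q$ cells are missed. We condition on this as well, again for each fixed $A$. Both probability estimates remain valid.

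\smallskip\noindent\emph{Absorbing the rest.}
Equally many cells are missed in each coordinate, so we can arrange them into disjoint sites $z$. For each $z$ in turn, choose uniformly an unused surviving pack that absorbs it. There are always at least $\eta^{3/4}q$ choices. Replace the pack by the switched sites. The result is a perfect matching, and all its sites have positive weight.

Let $v$ have positive weight, so that $\mu(v)\ge q^{1-d}/2$. It belongs to $A$ with probability $O(\alpha\mu(v))=o(\mu(v))$. Now fix $k$ and one of the $r$ packs, and suppose that $v$ arises from this pack as $u^k$. Then each site of the pack uses a specified cell of $v$, which has probability $O(q^{1-d})$. Given the draws, the remaining cell of $v$ is missed with probability $O(T\eta)$. Given also $M$, the pack is chosen for that cell with probability at most $1/(\eta^{3/4}q)$. Summing over $k$ and the packs, we see that $v$ arises as a switched site with probability $O(T\eta^{3/4}q^{1-d})=o(\mu(v))$.
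\end{proof}

\subsection{Blocks and the sweep}

Consider a labeling with the properties in Lemmas~\ref{lem:label} and~\ref{lem:load}. By Claim~\ref{cl:hyp}(1), there is a constant $h_0$ such that $d\rho_\phi(L)\le\theta$ for all spanned $L$ of height greater than $h_0$.

The sites on a rich hyperplane of height greater than $h_0$ form a \emph{long block}, which has \emph{capacity} $d$. For a rich hyperplane $L$ of height at most $h_0$, we divide the groups meeting $L$ into $d$ classes, adding each group in turn to the class with the least mass on $L$. The sites on $L$ from one class form a \emph{short block}, which has capacity $1$. By Lemma~\ref{lem:label}(1), it suffices to choose the matchings so that no block exceeds its capacity.

Let $m^+(G,B)$ be $1+\theta$ times the total mass of the sites of $G$ in a block $B$, and put $\mu_B=\sum_Gm^+(G,B)$. By Claim~\ref{cl:slack} and Lemma~\ref{lem:load},
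\[
m^+(G,B)\le3/g,\qquad \mu_B\le4\theta\ \text{ for long }B,\qquad \mu_B\le1-9\theta\ \text{ for short }B.
\]
Every site lies in $O(1)$ short blocks. Two sites of a group that share at most one cell lie in no common block. The incidence graph of groups and blocks has no cycle of length at most $8$, because such a cycle would give a closed non-backtracking walk in the graph of Lemma~\ref{lem:label}(3).

\begin{const}[The sweep]\label{con:sweep}
Each block carries numbers $F_B$ and $S_B$, initially $1$ and $0$. The \emph{weight} of a site is $W_v=\prod_{B\ni v}F_B$. A block is \emph{critical} if the number of chosen sites in it is one less than its capacity.

The groups take turns in a fixed order. Before the turn of $G$, the sweep \emph{halts}, and nothing changes afterwards, if one of the following holds.
\begin{itemize}
\item[(H1)] Some block has $S_B>\mu_B+2\theta$.
\item[(H2)] Some site of $G$ or of a later group has $W_v>T/4$.
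\item[(H3)] The function $w(v)=\phi(x(v))W_v$ on the sites of $G$ violates (a) or (b) of Lemma~\ref{lem:match}.
\end{itemize}
Otherwise, choose a perfect matching of $G$ by Lemma~\ref{lem:match}, so that each site $v$ is chosen with probability at most $(1+\theta)m_vW_v$.

For each block $B$ that meets $G$ and has $F_B\ne0$, let $p_B$ be the conditional probability that the matching has a site in $B$. First add $p_B/F_B$ to $S_B$. Then, if $B$ was critical before the turn, multiply $F_B$ by $0$ when the matching has a site in $B$, and by $1/(1-p_B)$ when it does not.
\end{const}

Every $F_B$ is either $0$ or at least $1$, so $w$ has the range required in Lemma~\ref{lem:match}. A matching has at most one site in each block, and a full block has $F_B=0$. Hence no capacity is ever exceeded. It remains to show that the sweep need not halt.

By (H2) we have $p_B\le T/g=o(1)$, and each increment of $S_B$ is at most $p_B$. By (H1), we therefore always have $S_B\le\mu_B+3\theta$. Let $\tau_B$ be the part of $S_B$ added while $B$ is critical. The update rule shows that $1/F_B=1-\tau_B$ until $B$ is full. Thus
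\begin{equation}\label{eq:F}
F_B\le1/\theta\ \text{ for short }B,\qquad \tau_B\le7\theta\ \text{ and }\ F_B\le e^{2\tau_B}\ \text{ for long }B.
\end{equation}

Each multiplier in the sweep has conditional mean $1$. At the turn of an earlier group, at most one of the blocks meeting $G$ is updated, as there are no $4$-cycles. Consequently:
\begin{equation}\label{eq:mart}
\begin{gathered}
\text{up to the turn of }G\text{, the product of }F_B\text{ over any set}\\
\text{of blocks meeting }G\text{ is a martingale starting at }1.
\end{gathered}
\end{equation}
For the same reason, $W_v\le T/2$ at all times up to the turn of the group of $v$.

For a block $B$ meeting $G$, let $Z(G,B)$ be either of the following two random variables:
\begin{itemize}
\item the amount added to $S_B$ at the turn of $G$;
\item the indicator that, at the turn of $G$, the block $B$ is not critical and receives a site.
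\end{itemize}
Both are zero if the sweep has halted by then.

\begin{lemma}\label{lem:moment}
Let $(G_i,B_i)$ be incident pairs with distinct groups $G_i$. Suppose either that all the $B_i$ are equal, or that they all meet a common group different from every $G_i$. Then, for any fixed choice between the two meanings of $Z$ for each $i$,
\[
\EE\prod_iZ(G_i,B_i)\le\prod_im^+(G_i,B_i).
\]
\end{lemma}

\begin{proof}
Up to the turn of $G_i$, define
\[
U_i=(1+\theta)\sum_vm_v\prod_{B\ni v,\ B\ne B_i}F_B,
\]
where $v$ runs over the sites of $G_i$ in $B_i$. At that turn, replace $U_i$ by $Z(G_i,B_i)$, and leave it unchanged afterwards. By \eqref{eq:mart}, $U_i$ is a martingale until then, and it starts at $m^+(G_i,B_i)$.

At the turn of $G_i$ we have $p_{B_i}\le F_{B_i}U_i$. Also $F_{B_i}\in\{0,1\}$ if $B_i$ is not critical. So in both cases $Z(G_i,B_i)$ has conditional mean at most $U_i$. Thus $U_i$ is a nonnegative supermartingale.

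It changes only at the turn of $G_i$, or of a group that shares with $G_i$ a block other than $B_i$. Suppose that $U_i$ and $U_j$ could change at the same turn, with $i\ne j$. Then there would be two different non-backtracking walks of length at most $4$ from the common block or group to the group whose turn it is. These would give a cycle of length at most $8$. So at most one factor changes at each turn, and $\prod U_i$ is a supermartingale.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:second}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose the labeling by Lemma~\ref{lem:label}. If it fails the conclusions of Lemma~\ref{lem:load}, we give up and set every $\tau_B$ to zero. Otherwise we run the sweep. We show that each of the three halting rules is triggered with probability $o(1)$.

\smallskip\noindent\emph{Rule} (H1). Fix the labeling and a block $B$. Let $\xi_G\le T/g$ be the increments of $S_B$, and let $k=\lceil\log^2n\rceil$. Lemma~\ref{lem:moment} gives $\EE e_k(\xi)\le\mu_B^k/k!$. By Claim~\ref{cl:tail}(1), the event $S_B>\mu_B+2\theta$ is negligible. There are only $O(n^{d^2})$ blocks.

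\smallskip\noindent\emph{Rule} (H2). Here we also average over the labeling. Fix a site $v$ of a group $G$. Let $\tau$ be the family of the numbers $\tau_B$, for the long blocks $B\ni v$, taken just before the turn of $G$. These numbers never decrease. If $W_v$ has exceeded $T/4=n^{10\beta}/4$ by then, \eqref{eq:F} shows that
\begin{equation}\label{eq:big}
\sum_B\tau_B\ge4\beta\log n.
\end{equation}

A turn contributes to $\tau_B$ only if $d-1$ earlier groups have placed sites in $B$, each at a time when $B$ was not critical. Therefore
\[
\tau_B\le\sum_{\mathcal G}\prod_{G'\in\mathcal G}Z(G',B).
\]
Here $\mathcal G$ runs over the $d$-sets of groups that meet $B$ and precede $G$. The variable $Z$ has its first meaning for the last group of $\mathcal G$, and its second meaning for the others.

Distinct blocks through $v$ have no group in common besides $G$. Put $k=\lceil10\log n\rceil$, expand $e_k(\tau)$, and apply Lemma~\ref{lem:moment} to each term. Given the labeling, we find that the expectation of $k!\,e_k(\tau)$ is at most
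\[
\sum_{A_1,\dots,A_k}\ \prod_{u\in A_1\cup\dots\cup A_k}(1+\theta)m_u.
\]
In this sum each $A_i$ is a set of $d$ sites lying on a spanned hyperplane through $v$. Moreover, $v$ and all $kd$ of these sites belong to different groups.

Each term depends on $O(\log n)$ cells. By Lemma~\ref{lem:label}, the expectation of the sum is at most twice what it is for independent uniform values. It follows that $\EE e_k(\tau)\le2R^k/k!$, where
\begin{equation}\label{eq:R}
R=\frac1{d!}\max_x\sum_{L\ni x}\big((1+\theta)\,d\,\rho_\phi(L)\big)^d\le\frac{2d^d\gamma}{d!}\log n\le\beta\log n.
\end{equation}
We have used Claim~\ref{cl:hyp}(2), the bound $1.1(1+\theta)^d(1+\frac1{2d})^d<2$, and \eqref{eq:const}.

Each $\tau_B$ is at most $7\theta$, and $7\theta k\le\beta\log n$. By Claim~\ref{cl:tail}(1), the probability of \eqref{eq:big} is at most $2\cdot3^{-k}\le n^{-10}$. There are fewer than $n^2$ sites.

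\smallskip\noindent\emph{Rule} (H3). Fix the labeling and a group $G$ of size $q$, and consider the weights just before the turn of $G$. Sites of $G$ that pairwise share at most one cell lie in no common block. So by \eqref{eq:mart}, the product of their weights has mean $1$.

For (a), fix a cell, and take a family of $q$ sites that all use it and are otherwise disjoint. The variables $\phi(x(v))(W_v-1)$ on this family satisfy the hypothesis of Claim~\ref{cl:tail}(2) with $M=T$. By symmetry, their average over all sites using the cell is a convex combination of the averages over such families. It therefore exceeds $\eta/2$ in absolute value with probability at most $2e^{-q\eta^2/(8T^2)}$, which is negligible. Together with Lemma~\ref{lem:load}(2), this gives (a).

For (b), fix $z$, and take a family of $\lfloor(q-1)/(d-1)\rfloor$ mutually disjoint packs that fit $z$. Among the sites of these packs and all their switched sites, any two share at most one cell. So the variables $W(z,y)-1$ satisfy the hypothesis of Claim~\ref{cl:tail}(2) with $M=T^{2d}\le q^{1/(10d)}$. As before, apart from a negligible event, the average of $W(z,y)$ over all packs that fit $z$ is at least $1/2$. The average of $w(z,y)$ is then at least
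\[
\tfrac12\big(1-\tfrac1{2d}\big)^{2d-1}>\tfrac16.
\]
A union bound over all groups, cells and sites deals with (H3).

\smallskip
With probability $1-o(1)$, then, the sweep chooses a perfect matching in every group and exceeds no capacity. The $dn$ chosen sites are pairwise disjoint. If a hyperplane contained $d+1$ of them, it would be rich by Lemma~\ref{lem:label}(1). But the blocks of a rich hyperplane have total capacity $d$. So the chosen sites give $dn$ distinct points in general position.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
The number $c_d$ increases with $d$, and $c_{17}>1.02$. Let $d\ge17$. Run the sweep only through a collection of groups of total size between $c_dn-2g$ and $c_dn$, fixed in advance, and apply the halting rules to the sites of these groups only.

The sets $A_i$ in the analysis of (H2) now come from this collection. So in \eqref{eq:R} the factor $d\rho_\phi(L)$ is replaced by $c_d\rho_\phi(L)$, and \eqref{eq:const} again gives $R\le\beta\log n$. All other steps hold unchanged for $d\ge17$. We obtain at least $c_dn-2g$ points in general position.
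\end{proof}

\section{The remaining dimensions}

The discussion in this section is heuristic. It suggests that some lower bound on $d$ is needed in Theorem~\ref{thm:main}, and that $330$ is not far from the right value.

We follow the reasoning of Guy and Kelly \cite{GK}. The grid has $\exp((1+o(1))(d-1)cn\log n)$ subsets of size $cn$. In high dimension, a typical central section of the unit cube has volume close to $\sqrt{6/\pi}$. Using this in place of $\sqrt2$ suggests that a random such subset has
\[
(d-1)cn\log n\cdot\big(12e^3c^2/d^3\big)^{d/2}e^{o(d)}
\]
coplanar $(d+1)$-tuples. If these behaved independently, sets in general position would exist only up to $c\approx(d^3/12e^3)^{1/2}$. This reaches $d$ at about $d=12e^3\approx241$.

\begin{conj}
There is an $\varepsilon>0$ such that $f_3(n)\le(3-\varepsilon)n$ for all large $n$.
\end{conj}

\begin{question}
What is the least $d\ge2$ for which $f_d(n)=dn$ holds for all large $n$?
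\end{question}

Finally, our construction depends on $n$, so the extensible problem of \cite{NNW} has a high-dimensional version that we leave open.

\begin{question}
For large $d$, how large can $\liminf_{n\to\infty}|S\cap[n]^d|/n$ be for a set $S\subseteq\zz^d$ in general position?
\end{question}

\end{document}
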